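# Hyperbolic knots in the 3-sphere with meridian longer than 5.8

Claude

*Autonomous unpublished manuscript*

**Abstract.** It has been conjectured that the meridian of a hyperbolic knot in $S^3$ has length at most 4. We disprove this. We show that the supremum of meridian lengths equals the optimal constant $\Lambda$ of a horodisc packing problem on punctured spheres, and that $5.828<\Lambda<5.999$. The lower bound also disproves a conjecture of Hoffman and Purcell. The upper bound improves the 6-theorem uniformly for finite and reducible fillings.

## 1. Introduction

For a hyperbolic knot $K$ in a closed orientable 3-manifold, let $\ell(K)$ be the length of its meridian on the maximal cusp. The best previous results are as follows.

- Agol [Ag, §7] and Purcell [Pu] found knots in $S^3$ with $\ell(K)$ approaching 4 from below. It was conjectured that $\ell(K)\le4$ for all hyperbolic knots in $S^3$; see [HP, §1], [BK] and [FKP].
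- Goerner found a link in $S^3$ all of whose meridians have length $\sqrt{21}\approx4.58$. The survey [FKP] reports this example and asks whether it is optimal for links.
- The 6-theorem of Agol and Lackenby [Ag, La] gives $\ell(K)\le6$ in $S^3$. The inequality is strict [ACFGK], but no uniform bound below 6 was known.

Let $\Lambda$ be the supremum of all $L$ for which some complete finite-area hyperbolic punctured sphere has disjoint embedded cusp neighbourhoods, one at each puncture, all of boundary length at least $L$. Hoffman and Purcell [HP] proved that $\Lambda\ge10/\sqrt3=5.7735\ldots$ and conjectured that this is optimal. They related $\Lambda$ to reducible fillings of manifolds with many cusps.

**Theorem A.** *Let $Y$ be a closed connected orientable 3-manifold.*

1. *For every $L<\Lambda$ there is a hyperbolic knot $K\subset Y$ with $\ell(K)>L$.*
2. *Suppose $Y$ is reducible or has finite fundamental group. Then for every hyperbolic link in $Y$, and every choice of disjoint embedded cusp neighbourhoods, some meridian has length at most $\Lambda$.*

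**Theorem B.** $\;3+2\sqrt2\le\Lambda\le6-\frac1{910}$.

Consequently
$$5.828<\sup\{\ell(K):K\subset S^3\text{ a hyperbolic knot}\}=\Lambda<5.999 .$$
So the proposed bounds $4$, $\sqrt{21}$ and $10/\sqrt3$ all fail. Moreover, filling along slopes longer than $\Lambda$ always gives an irreducible manifold with infinite fundamental group, and this threshold is sharp even with one cusp. We do not determine the exact value of $\Lambda$, and we do not give diagrams of the knots.

**Method.** Martelli, Petronio and Roukema [MPR] study exceptional fillings through a many-cusped parent manifold assembled from ideal polyhedra. They find that one meridional filling, which collapses the parent whatever the other coefficients are, accounts for almost all exceptional fillings of its descendants. Our construction has a similar feature. We build a parent in which one meridional filling yields $Y$ for all integral coefficients on the other cusps, and in which that meridian is long. Then we send the other coefficients to infinity.

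The parent is built using Brooks's circle packing method [Br], as in [HP]. We also use the scooping and doubling construction of Fuchs, Purcell and Stewart [FPS], which generalises fully augmented links, and Myers's hyperbolic tangles [My].

We will use the following standard fact twice.

**(P)** *Suppose hyperbolic surfaces or 3-manifolds $M_j$ converge geometrically to a finite-volume manifold $M$, and certain cusps of $M$ remain cusps in $M_j$. Then disjoint embedded closed neighbourhoods of those cusps persist for large $j$, with converging boundary metrics.*

Indeed, horoballs with distinct centres meet if and only if their horospheres do. So the condition says that a compact hypersurface is embedded, and this is an open condition.

## 2. The lower bound for $\Lambda$

As in [HP], we decorate a subdivided icosahedron with ideal triangles and quadrilaterals. The new ingredient is an asymmetric pattern of quadrilaterals.

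Give an ideal triangle its three mutually tangent horodiscs. Each corner then has horocyclic length 1.

For $1\le a\le2$, take the ideal quadrilateral with vertices $\infty,0,a/2,a$. Give it the horodisc of height 1 at $\infty$, and horodiscs of diameters $1,a^2/4,1$ at the other vertices. Consecutive horodiscs are tangent, and opposite ones have disjoint interiors. The corner lengths are $a,2/a,a,2/a$. Each horodisc meets only its two adjacent sides. This is clear at $\infty$, and moving another vertex to $\infty$ gives the same picture with parameter $a$ or $2/a$.

Now take a triangulation of $S^2$ by equilateral triangles. Choose some rhombi (unions of two adjacent triangles) with disjoint interiors, and give each a parameter $a\in[1,2]$. Replace each rhombus by the corresponding quadrilateral, with length $a$ at its acute corners and $2/a$ at its obtuse corners. Replace the other triangles by ideal triangles. Glue so that the tangency points on the edges match.

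The horocycles close up. We therefore get a complete hyperbolic punctured sphere with disjoint embedded open cusp neighbourhoods. A rhombus with $a=1$ contributes the same lengths as two triangles, so it may be ignored.

Fix $5<L<3+2\sqrt2$, and put
$$a_0=L-4,\qquad a_{s+1}=\max\{1,\;L-3-2/a_s\}.$$
Since $a+2/a\ge2\sqrt2$, we have $L-3-2/a_s\le a_s-(3+2\sqrt2-L)$. So the sequence lies in $[1,2]$, is nonincreasing, and is eventually equal to 1.

In the lattice $\mathbb Z[e^{i\pi/3}]$, let $d_j=e^{i\pi/3}$ for even $j$ and $d_j=e^{-i\pi/3}$ for odd $j$. For $j,k\ge0$, give the parameter $a_{j+k}$ to the rhombus $B_{j,k}$ with vertices
$$j+kd_j+\{0,\;1,\;d_j,\;1+d_j\}.$$
These rhombi form strips lying alternately above and below the real axis. They have disjoint interiors and lie in a sector of angle $2\pi/3$ at the origin. Only finitely many have parameter different from 1.

Subdivide an icosahedron finely, and put a copy of this finite pattern at each of its twelve vertices of degree 5, with the copies disjoint. The cusp lengths are as follows.

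- At an origin, the length is $4+a_0=L$.
- The point $j+kd_j\ne0$ is an acute corner of $B_{j,k}$. It is an obtuse corner of $B_{j,k-1}$ if $k\ge1$, and of $B_{j-1,0}$ if $k=0$. With $s=j+k-1$, its length is $3+a_{s+1}+2/a_s\ge L$.
- The point $j+1+kd_j$ with $k\ge1$ is an acute corner of $B_{j,k-1}$ and an obtuse corner of $B_{j,k}$. With the same $s$, its length is $3+a_s+2/a_{s+1}\ge3+a_s+2/a_s>L$.
- At every other vertex, the length is 6.

Hence $\Lambda\ge3+2\sqrt2$. ∎

## 3. A circle packing lemma

The next lemma is a version of Brooks's theorem [Br]. We include a proof because we need to prescribe some of the discs and to allow cusps.

Let $G$ be a geometrically finite Kleinian group with domain of discontinuity $\Omega$. Let $\mathcal D$ be a $G$-invariant, locally finite family of closed round discs in $\Omega$ with disjoint interiors. The components of $\Omega\setminus\bigcup\mathcal D$ are called *interstices*. An interstice bounded by a cycle of three or four tangent discs is a *triangle* or a *quadrilateral*. A quadrilateral is *packable* if finitely many discs can be inserted in it so that only triangles remain.

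**Lemma 1.** *Suppose the quadrilaterals have trivial stabilisers and form finitely many $G$-orbits. Let $\hat G$ be generated by $G$ and the reflections in the boundary circles of $\mathcal D$. Then there are quasiconformal homeomorphisms $f_j\to\mathrm{id}$ of the sphere, fixing three prescribed points, such that $f_j\hat Gf_j^{-1}\subset\mathrm{Isom}(\mathbb H^3)$ and every quadrilateral of $f_j(\mathcal D)$ is packable.*

The discs of $f_j(\mathcal D)$ are round, because their boundaries are fixed by reflections.

*Proof.* **An invariant.** Label the sides of a quadrilateral $Q$ left, top, right and bottom. Let $\operatorname{mod}Q$ be the modulus of the family of curves in $Q$ from top to bottom.

Make the top and bottom circles concentric, so that the left and right discs are congruent. Let $\nu(Q)>1$ be the angle between their centres, measured through $Q$, divided by the angle between the centres of two tangent such discs. If top and bottom are tangent, use a strip and distances instead.

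The function $\nu$ is continuous. If $\nu$ is an integer, a chain of congruent discs packs $Q$. If $\nu>2$, inserting the first disc of this chain at the left cuts off two triangles and lowers $\nu$ by 1.

Let $\nu^*$ be the invariant obtained by exchanging the labels left $\leftrightarrow$ top and right $\leftrightarrow$ bottom. This exchange inverts the modulus. Growing a disc from the top left corner until it touches a third side shows that $\max(\nu,\nu^*)\ge2$.

Up to Möbius maps, the quadrilaterals with $2\le\nu\le3$ form a compact family. So their moduli lie in some interval $[1/\kappa,\kappa]$. By monotonicity of the modulus, $\nu\ge2$ implies $\operatorname{mod}Q\ge1/\kappa$. Applying this also to $\nu^*$ gives
$$\operatorname{mod}Q<1/\kappa\ \Rightarrow\ \nu<2,\qquad\operatorname{mod}Q>\kappa\ \Rightarrow\ \nu>2.\tag{1}$$

**Shrinking the quadrilaterals.** In each quadrilateral, equivariantly, insert discs as above while $\nu>2$, and exchange labels when $\nu<2$. If $\nu$ is ever an integer, pack the quadrilateral and disregard it from then on.

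For the remaining orbits, indexed by $s=1,\dots,q$, we obtain nested quadrilaterals $Q^s_1\supset Q^s_2\supset\cdots$ with $2<\nu<3$. The bottom right corner is never removed. The two sides not at this corner are replaced infinitely often, by discs whose diameters tend to zero. Hence $Q^s_j$ shrinks to that corner.

Let $\hat G_j$ be generated by $\hat G$ and the reflections in the discs inserted up to stage $j$. Every nontrivial product of the reflections carries each interstice into a disc. So the $\hat G_j$-translates of $Q^1_j,\dots,Q^q_j$ are pairwise disjoint.

**Deforming.** Let $\tau\in[1/(2\kappa),2\kappa]^q$. Uniformise $Q^s_j$ as a rectangle, and take the Beltrami coefficient of the affine stretch to modulus $\tau_s$. Extend these coefficients $\hat G_j$-invariantly, and by zero elsewhere. The normalised solution $f_{j,\tau}$ is $2\kappa^2$-quasiconformal, depends continuously on $\tau$, and conjugates $\hat G_j$ into $\mathrm{Isom}(\mathbb H^3)$.

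By (1), the function $\nu(f_{j,\tau}(Q^s_j))-2$ has opposite signs on the two faces of the cube where $\tau_s$ is extreme. The Poincaré–Miranda theorem gives a common zero of these $q$ functions. Let $f_j$ be the corresponding map. It makes every quadrilateral packable.

**Convergence.** A subsequence of $(f_j)$ converges to a quasiconformal map $f$. Its Beltrami coefficient is invariant under the discrete group $\hat G_\infty=\bigcup_j\hat G_j$. It vanishes on every interstice that appears at some stage and is never subdivided afterwards.

Take a Dirichlet domain for $\hat G_\infty$ centred outside the half-spaces over all the discs. Its ideal boundary misses the interiors of all the discs. So it lies in the union of the interstices just mentioned, countably many circles, and the limit set of $G$. That limit set has measure zero by Ahlfors's theorem for geometrically finite groups.

Sullivan's theorem [Su] says that an invariant Beltrami coefficient of any discrete group vanishes almost everywhere outside the orbit of the ideal boundary of a Dirichlet domain. Thus $f$ is conformal, and so it is the identity. ∎

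## 4. Proof of Theorem A(1)

Fix $0<L<\Lambda$ and $h>1$. It suffices to find a hyperbolic knot in $Y$ with meridian longer than $L/h^2$.

Choose a hyperbolic sphere $F$ with punctures $p_0,\dots,p_n$, where $n\ge2$, having disjoint embedded closed cusp neighbourhoods of length $L$.

### Step 1. Joining $p_1,\dots,p_n$ into one cusp

The Fuchsian 3-manifold of $F$, together with its conformal boundary, is $F\times[-1,1]$. For each $k=1,\dots,n$, choose upper half-space coordinates $(z,t)$, with $z=x+iy$, such that:

- $p_k$ is at $\infty$, with peripheral generator $z\mapsto z+L$;
- the plane $y=0$ covers $F$, and $y>0$ is the side facing $F\times\{1\}$.

Nearest-point projection to this plane is $(x,y,t)\mapsto(x,0,\sqrt{y^2+t^2})$. It sends both $\{t\ge1\}$ and $\{|y|\ge1\}$ into the horodisc at $p_k$. So, modulo $z\mapsto z+L$, the union of these two sets embeds in the Fuchsian manifold, and the unions for different $k$ are disjoint.

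Delete $\{|y|>1\}$ at each of $p_1,\dots,p_n$. Glue the wall $y=1$ at $p_k$ to the wall $y=-1$ at $p_{k+1}$ by $z\mapsto z-2i$, where $p_{n+1}$ means $p_1$. This is a Klein–Maskit combination.

The pieces $\{t\ge1,\ |y|\le1\}$ fit together into an embedded rank-two cusp neighbourhood $C$. The result is therefore a complete hyperbolic manifold $M=\mathbb H^3/G$. The gluing extends to the conformal boundary, giving the conformal boundary $\Sigma$ of $M$. The union $M\cup\Sigma$ is compact outside $C$ and the rank-one cusp at $p_0$, so $G$ is geometrically finite.

Topologically,
$$M\cup\Sigma=N\setminus(K\cup e_0).$$
Here $N$ is obtained from $S^2\times[-1,1]$ by identifying a disc about $(p_k,1)$ with a disc about $(p_{k+1},-1)$, for $k=1,\dots,n$. Call the resulting properly embedded disc $D_k$. The knot $K$ is the union of the arcs $p_k\times[-1,1]$ for $k\ge1$, and $e_0=p_0\times[-1,1]$. The meridian of $K$ has length $L$ on $\partial C$.

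Normalise $G$ so that $\{t\ge1\}$ covers $C$ and the meridian is $m(z)=z+L$. Euclidean diameters below refer to this normalisation.

### Step 2. Packing the conformal boundary

The image of $\{t\ge1/6\}$ in $M$ is the union of $C$ and a compact set. It misses the half-space over any sufficiently small round disc about a point of $\Sigma$. It also misses the half-spaces over sufficiently deep horodiscs at the two punctures of $\Sigma$. Every lift of such a disc or horodisc has Euclidean diameter at most $1/3$. Call a subset of such a disc or horodisc *small*.

Choose finitely many small round discs in $\Sigma$, with disjoint interiors, as follows.

1. At each puncture, use a coordinate in which the peripheral generator is a unit translation. Take one disc of diameter 1, very deep in the cusp. It is tangent to itself and cuts off a small once-punctured monogon.
2. Cover each curve $\partial D_k$ by a closed necklace of equal tangent discs, centred on the line $y=1$ in the coordinates at $p_k$.
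3. Add chains of discs that cut the remaining compact part of $\Sigma$ into small polygons. Then add discs until each polygon has three or four sides.

The last step is standard [Br, FPS]. In a polygon with $s\ge5$ sides, the medial axis is a tree with $s$ leaves. The inscribed disc at a centroid of this tree leaves polygons with at most $s/2+2<s$ sides.

Lift this configuration and apply Lemma 1, with $f_j$ fixing $0,L,\infty$. Then $f_j$ commutes with $m$. It also conjugates the rank-two translation lattice at $\infty$ to a translation lattice. Since $f_j\to\mathrm{id}$, it follows that
$$f_j(z)-f_j(z')-(z-z')\to0\quad\text{uniformly when }|z-z'|\text{ is bounded}.\tag{2}$$

Let $g\in G$ have lower left entry $c\ne0$, as a matrix in $\mathrm{SL}_2(\mathbb C)$. Then
$$|g(\infty)-gmg^{-1}(\infty)|=\frac1{|c|^2L}.$$
The horoball $\{t\ge h\}$ misses its $g$-image exactly when $|c|h>1$, that is, when this distance is less than $h^2/L$. In $G$ all these distances are less than $1/L$. By (2), for large $j$ they are all less than $h^2/L$ in $f_jGf_j^{-1}$. Also by (2), all discs and interstices then have diameter less than $1/2$.

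Fix such a $j$, replace $G$ by $f_jGf_j^{-1}$, and pack the quadrilaterals. The topology is unchanged, since a quasiconformal conjugacy extends to a homeomorphism of the manifolds with their conformal boundaries [Mc, Corollary B.23]. We now have the following.

- The horoball $\{t\ge h\}$ covers an embedded cusp neighbourhood $C'$ with meridian length $L/h$.
- All interstices in $\Sigma$ are triangles, except for two once-punctured monogons.
- All lifted discs and interstices have diameter less than $1/2$.

Let $\Gamma_0\subset\partial N$ be the graph with one vertex in each interstice and one edge through each tangency point. It is trivalent, except for two univalent vertices at the ends of $e_0$.

The curves $\partial D_k$ are disjoint cycles in the cell decomposition dual to $\Gamma_0$. The surface $\partial N\setminus(\partial D_2\cup\dots\cup\partial D_n)$ is connected. Hence $\Gamma_0$ has a spanning tree $T$ that misses $\partial D_2,\dots,\partial D_n$. For $2\le k\le n-1$, choose an edge $e_k$ through a tangency of the $k$th necklace. It crosses $\partial D_k$ once and misses the other curves $\partial D_l$.

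### Step 3. Scooping and doubling

Call the discs of the packing *white*. The corners of each lifted interstice lie on a circle orthogonal to the adjacent white discs. For a monogon this holds because the adjacent discs are the translates of one disc by a parabolic. Call the disc bounded by this circle and containing the interstice *black*.

A black disc lies in the union of its interstice and the adjacent white discs, so its diameter is less than $3/2$. Within each white disc, the black circles cut out the ideal polygon spanned by the tangency points. In particular, the black discs have disjoint interiors.

Remove from $M$ the open half-spaces over all white and black discs. By the diameter bounds, this does not touch $C'$. What remains has totally geodesic white and black faces meeting at right angles. The open discs cover $\Sigma$ except for the tangency points. So the only ends are $C'$, rectangular cusps at the tangency points, and an annular cusp along $e_0$. Hence the volume is finite.

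Double this manifold along its white faces, and call the result $W$. It is a finite-volume hyperbolic manifold with totally geodesic boundary, and it contains $C'$. Each black face is an ideal triangle or a once-punctured ideal monogon, so it doubles to a thrice-punctured sphere.

Let $DN$ be the double of $N$, and let bars denote mirror copies. The graph $\Gamma=\Gamma_0\cup e_0\cup\bar e_0\subset DN$ is trivalent. Let $U$ be a union of small open balls about its vertices. Then
$$W\cong DN\setminus(K\cup\bar K\cup\Gamma\cup U).$$
Write $S_u$ for the boundary sphere of the ball about a vertex $u$.

### Step 4. The parent link

Let $X$ be $Y$ with one open ball removed for each vertex of $\Gamma$. Glue $X$ to $DN\setminus U$ to form a closed orientable manifold $Z$. Join the endpoints of the edges of $\Gamma$ by disjoint arcs in $X$, as follows.

- Each edge $e$ of $T$, and each edge $e\in\{\bar e_0,e_2,\dots,e_{n-1}\}$, is closed up by one arc to form a knot $\gamma(e)$.
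- All the other edges, including $e_0$, are joined into a single knot $\gamma$.

Myers [My, Theorem 1.1] proved the following. In a compact connected orientable 3-manifold, let a nonempty compact proper 1-manifold meet every boundary sphere in at least two points. Then it is homotopic, relative to its endpoints, to one whose exterior is Haken, boundary-irreducible, atoroidal and anannular.

Choose our arcs in this way. By Thurston's hyperbolisation theorem [Th], their complement in $X$ is hyperbolic of finite volume, with parabolic meridians and totally geodesic boundary consisting of thrice-punctured spheres.

Every homeomorphism between hyperbolic thrice-punctured spheres is isotopic to an isometry. So this structure glues to that of $W$. The result is complete, because the annular cusp sections match when all their meridians are given the same small length.

Let $J$ be the link consisting of $\bar K$, $\gamma$ and all the $\gamma(e)$. We have shown that $Z\setminus(K\cup J)$ is hyperbolic of finite volume and contains $C'$ isometrically.

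### Step 5. Collapsing the parent

**Lemma 2.** *Let $A_1,\dots,A_q$ be disjoint spheres and $J_1,\dots,J_q$ disjoint knots in a closed orientable 3-manifold. Suppose $J_s$ meets $A_s$ transversely in one point, and $J_{s'}\cap A_s=\emptyset$ for $s'>s$. Then every integral surgery on $J_1\cup\dots\cup J_q$ gives the manifold obtained by cutting along all the spheres and capping with balls.*

*Proof.* First do the surgeries on $J_2,\dots,J_q$, which miss $A_1\cup J_1$. A regular neighbourhood of $A_1\cup J_1$ is a punctured $S^2\times S^1$, and any integral surgery on $J_1$ turns it into a ball. The result is the same as cutting along $A_1$ and capping. That operation commutes with the other surgeries, so we can induct. ∎

Let $S_0=S^2\times\{0\}\subset N$, and let $S_k$ be the double of $D_k$ for $2\le k\le n$. Choose a root of $T$. Pair spheres with components of $J$ in the following order. In the last row, list children before their parents.

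| Sphere | Its partner, meeting it once | Other components of $J$ that may meet it |
|---|---|---|
| $S_0$ | $\gamma$ | none |
| $S_n$ | $\bar K$ | $\gamma$ |
| $S_k$, for $2\le k\le n-1$ | $\gamma(e_k)$ | $\gamma$, $\bar K$ |
| $\bar S_0$ | $\gamma(\bar e_0)$ | $\bar K$ |
| $S_u$, for $u$ not the root | $\gamma(e)$, where $e$ joins $u$ to its parent | components from earlier rows, and partners of the children of $u$ |

Every component of $J$ appears exactly once as a partner, and the hypotheses of Lemma 2 hold.

Cut $N$ along $S_0,D_2,\dots,D_n$, and cap the two copies of $S_0$. This gives two balls joined along $D_1$, which is a ball. So cutting and capping $DN$ along $S_0,\bar S_0,S_2,\dots,S_n$ gives $S^3$. Cutting and capping $Z$ along all the spheres in the table therefore gives $S^3\#Y=Y$.

Thus **every integral surgery on $J$ turns $Z$ into $Y$**. The knot $K$ becomes a knot in $Y$ with the same meridian.

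Let all the surgery coefficients tend to infinity. By Thurston's hyperbolic Dehn filling theorem, the complements of these knots are eventually hyperbolic, and they converge geometrically to $Z\setminus(K\cup J)$. By (P), they contain embedded cusp neighbourhoods whose meridian lengths tend to $L/h>L/h^2$. ∎

## 5. Proof of Theorem A(2)

Let $\ell$ be the length of the shortest meridian. We use two facts from the proof of the 6-theorem.

First, since $Y$ is reducible or has finite fundamental group, there is a pleated map of a hyperbolic punctured sphere $F$ into the link complement with the following properties [La, proof of Theorem 3.1]. All punctures but at most one map to nonzero multiples of meridians. No essential simple arc maps to an arc homotopic into a cusp.

Second, those punctures have disjoint embedded open cusp neighbourhoods in $F$ of length at least $\ell$ [Ag, proof of Theorem 5.1]. To see this, pull back very deep cusp neighbourhoods and expand by the same distance in $F$ and in the link complement. The map is 1-Lipschitz, so a premature tangency in $F$ would give an essential simple arc mapping into a cusp.

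It remains to remove the exceptional puncture, if there is one. Using Fenchel–Nielsen coordinates, open it to a geodesic boundary of length $\varepsilon$, and double along that boundary. The double is a punctured sphere. As $\varepsilon\to0$, each half converges geometrically to $F$. By (P), for any $\ell'<\ell$ and small $\varepsilon$, all punctures of the double have disjoint embedded cusp neighbourhoods of length at least $\ell'$. Hence $\ell\le\Lambda$. ∎

## 6. The upper bound for $\Lambda$

Suppose a punctured sphere has disjoint embedded cusp neighbourhoods, all of length $L$. We show that $L\le6-1/910$.

### Delaunay coordinates

Take an ideal triangulation refining the Epstein–Penner decomposition. For an edge $e$, put $\lambda_e=\exp(\delta_e/2)\ge1$, where $\delta_e$ is the distance along $e$ between the horodiscs at its ends. We use the following facts from [Pe].

- The $\lambda$-lengths $a,b,c$ of a triangle are the sides of a Euclidean triangle. Call its opposite angles $A,B,C$.
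- The horocyclic arc at the corner opposite $a$ has length $a/(bc)$, which equals $\cos B/b+\cos C/c$.
- The two Euclidean angles $A_e,A'_e$ opposite an edge satisfy $\cos A_e+\cos A'_e\ge0$.

Count all incidences with multiplicity. At each vertex $v$ we then have
$$L=\sum_{e\ni v}y_e,\qquad y_e=\frac{\cos A_e+\cos A'_e}{\lambda_e}.$$

Since $a^2=(b-c)^2+4bc\sin^2(A/2)$, we have $a\ge2\sin(A/2)$. Define
$$g(A)=\frac{\cos A}{\min\{\sqrt2,\ \max\{1,\,2\sin(A/2)\}\}}.$$
Then
$$y_e\le g(A_e)+g(A'_e).\tag{3}$$
If neither angle is obtuse, this holds term by term. Otherwise $\lambda_e\ge\sqrt2$, so $y_e\le(\cos A_e+\cos A'_e)/\sqrt2$. Then (3) follows because $g(A)\ge\cos A/\sqrt2$ for every $A$.

### A weighted inequality

**Lemma 3.** *Give the angles of a Euclidean triangle positive weights $W_A,W_B,W_C$ whose pairwise ratios are at most $\rho=23/20$. Then $\sum W_A\,g(A)\le\frac12\sum W_A$, where both sums run over the three angles.*

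*Proof.* Suppose $A\ge\pi/3$, and put $\mu=2\sin(A/2)$. We claim that
$$\tfrac12-g(A)\ge\rho(\mu-1).$$
For $\mu\le\sqrt2$, the left side equals $(\mu-1)(\frac12+\frac1\mu)$, and $\frac12+\frac1{\sqrt2}>\rho$. For $\mu\ge\sqrt2$, the difference of the two sides is
$$\frac12+\frac{\mu^2-2}{2\sqrt2}-\rho(\mu-1)\ \ge\ \frac12+\rho-\frac{1+\rho^2}{\sqrt2}\ >\ 0.$$

Let $\psi(t)=\sin(\pi/6+t)-\frac12$. This function is concave on $[0,2\pi/3]$, and $\psi(0)=0$. By the claim, an angle $\pi/3+t$ with $t\ge0$ has $\frac12-g\ge2\rho\,\psi(t/2)$. An angle $\pi/3-t$ has $g-\frac12=\psi(t)$.

The deviations $t$ of the large angles and those of the small angles have the same sum $\tau$, and there are at most two small angles. By concavity,
$$\sum_{\text{large}}2\psi(t/2)\ \ge\ 2\psi(\tau/2)\ \ge\ \sum_{\text{small}}\psi(t).$$
So $\sum_{\text{large}}(\frac12-g)\ge\rho\sum_{\text{small}}(g-\frac12)$, and the lemma follows. ∎

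Let $w$ be a positive function on the vertices whose ratio across any edge is at most $13/10$. For an edge $e$ with ends $u,v$, put $W_e=w(u)+w(v)$. Within a triangle, these edge weights have ratios at most $(1+13/10)/2=\rho$. Give each angle the weight of its opposite edge. Then (3) and Lemma 3 give
$$L\sum_vw(v)=\sum_eW_e\,y_e\le\sum_eW_e=\sum_vw(v)\deg v.\tag{4}$$

### Choosing the weights

Let $V_-$ be the set of vertices of degree at most 5, and $V_+$ the set of vertices of degree at least 7. Put $E=\sum_{V_-}(6-\deg v)$. Euler's formula gives $\sum_{V_+}(\deg v-6)=E-12$.

Give the sphere the flat cone metric $d$ in which every triangle is equilateral of side 1. Distinct vertices are at distance at least 1. Put $r=10/13$ and
$$\delta(x)=\min\{d(x,V_-),\ 1+d(x,V_+)\},\qquad w(v)=r^{\delta(v)}.$$
The function $\delta$ is 1-Lipschitz, so (4) applies. Since $w=1$ on $V_-$ and $w=r$ on $V_+$,
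$$\sum_vw(v)(6-\deg v)=E-r(E-12)>\tfrac3{13}E.\tag{5}$$

To bound $\sum w$, let $v$ be a vertex of degree 6. Follow a shortest path to $v$ realising $\delta(v)$, and let $u\in V_-\cup V_+$ be the last cone point on it. The rest of the path is straight, and $w(v)=w(u)\,r^{d(u,v)}$.

This straight segment develops to a lattice vector in one of the $\deg u$ half-open sectors of angle $\pi/3$ at $u$. The sector and the vector determine $v$. The $k$th row of a sector has $k$ lattice points, each at distance at least $k\sqrt3/2$ from the apex. We have $r^{\sqrt3/2}<4/5$ and $\sum_{k\ge1}k(4/5)^k=20$. Therefore
$$\sum_vw(v)\le\sum_{u\in V_-\cup V_+}w(u)(1+20\deg u)\le101E+141\,rE<210E.\tag{6}$$

Combining (4), (5) and (6),
$$6-L\ \ge\ \frac{\sum_v w(v)(6-\deg v)}{\sum_v w(v)}\ >\ \frac3{13\cdot210}=\frac1{910}.$$
Together with Section 2, this proves Theorem B. ∎
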